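\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\cS{\mathcal S}
\newcommand\cG{\mathcal G}
\newcommand\cV{\mathcal V}
\newcommand\id{\mathrm{id}}
\newcommand\jp[1]{\langle #1\rangle}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title[Exact realization of area-preserving maps]{Exact realization of area-preserving maps by the Newton equation with a time-dependent potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The motion of a particle on a line in a time-dependent potential defines an area-preserving transformation of the phase plane. Such transformations are known to approximate every area-preserving map on compact sets. Producing a given map exactly is harder, because the potential acts in the same way on all particles at a given position, whatever their momenta.

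In this paper we prove that, for every $T>0$, the time-$T$ maps of smooth, asymptotically quadratic potentials are precisely the smooth, asymptotically linear, area-preserving diffeomorphisms of the plane. In particular, the one-dimensional Liouville equation is exactly controllable by its potential, in arbitrarily short time, on the orbits of this group.
\end{abstract}

\section{Introduction}

The Newton equation
\beq
\label{newton}
\dot x=p,\qquad \dot p=-V_x(t,x),\qquad x,p\in\RR,\quad 0\le t\le T,
\eeq
is the standard model of a particle steered by an external field. Its trajectories are the characteristics of the vector field
\beq
\label{L}
L=\partial_t+p\,\partial_x-V_x(t,x)\,\partial_p,
\eeq
and $LF=0$ is the Liouville equation for a density of such particles. The time-$T$ map $\Phi_V$ of (\ref{newton}) is area-preserving, by which we always mean $\det D\Phi_V=1$. If $V$ is regarded as a control, it is natural to ask which area-preserving maps are of the form $\Phi_V$. This reachability problem was recently raised for the Liouville equation by Borz\`i, Caponigro and Vicari \cite{BCV}. For potential forces they give necessary conditions, and they describe the realization of a given rearrangement as an overdetermined requirement.

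In this paper we solve the problem on the line. Fix $0<\nu<1$, and put $z=(x,p)$, $\jp{z}=(1+|z|^2)^{1/2}$. Let $\cV_T$ be the class of smooth potentials
\beq
\label{classV}
V=\tfrac12 q(t)x^2+W(t,x),\qquad |\partial_t^j\partial_x^kW|\le C_{jk}\jp{x}^{-\nu-k},
\eeq
which vanish for $t$ near $0$ and near $T$. Let $\cG$ be the group of smooth area-preserving diffeomorphisms $\phi$ of the plane such that, for some $A\in SL_2(\RR)$,
\beq
\label{classG}
|\partial^\alpha(\phi(z)-Az)|\le C_\alpha\jp{z}^{-1-\nu-|\alpha|}\quad\mbox{for all }\alpha .
\eeq
We prove (Theorem~\ref{th:main}) that
\beq
\label{result}
\{\Phi_V:\ V\in\cV_T\}=\cG\qquad\mbox{for every } T>0 .
\eeq
Thus every compactly supported area-preserving diffeomorphism, however far from the identity, coincides on the whole plane with the time-$T$ map of a Newton equation. If the map is close to the identity, a small perturbation of the harmonic oscillator, acting during any time longer than half a period, is enough (Theorem~\ref{th:local}). As an application we obtain a shortcut to adiabaticity in which one potential serves all energy shells up to a given size. The potential constructed in \cite{JDPS} serves one shell and in general depends on it.

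The earlier results for (\ref{newton}) are approximate. Turaev \cite{Tu} and Berger and Turaev \cite{BT} approximate Hamiltonian maps by compositions of shears. Kazandjian, Pozzoli and Sigalotti \cite{KPS} prove that, in any dimension and with finitely many scalar controls, the maps $\Phi_V$ approximate every Hamiltonian diffeomorphism on compact sets in small time; they also obtain exact control of finite sets of points. See \cite{BP} for further approximation results. Exact realization is known when more freedom is available: for Hamiltonians which are merely convex in $p$ \cite{Mo2}, for vector fields multiplied by arbitrary functions \cite{AC}, and for gradient flows \cite{AG}. The forces constructed in \cite{BCV} depend on the momentum.

The closest work is that of Clarke \cite{Cl}, who proves that every symplectic embedding of a disc sufficiently close to the identity is a return map of the geodesic flow of a nearly round sphere (he also reports an independent preprint with a similar claim). We share with it the general plan: pass to generating functions, invert a normal operator on the space of orbits, and apply a Nash--Moser iteration. This plan goes back to Guillemin \cite{Gu}; see also \cite{AMN,ABB}. The result of \cite{Cl} is perturbative and controls the map on a compact disc only. To obtain (\ref{result}) we have to control trajectories of all energies at once. We do this by means of an exact identity, which turns the normal operator into a nonlocal elliptic operator with an explicit kernel.

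The identity comes from solutions of the equation for $L$ which are holomorphic in the momentum. Such solutions are a standard tool for the Benney system \cite{KM} and for the dispersionless Kadomtsev--Petviashvili equation \cite{GS}; here we need only Cauchy integrals. The resulting commutation formula is the counterpart of the one of Pestov and Uhlmann \cite{PU}, and our use of it resembles the bilinear virial identities of Planchon and Vega \cite{PV}.

We remark that our results concern one degree of freedom. We do not know whether they have an analogue in higher dimensions.

\section{Trajectories, first integrals and generating functions}
\label{sec:mech}

We identify the plane with $\CC$, $z=x+ip$, and denote by $J$ the multiplication by $-i$, so that $J\nabla h$ is the Hamiltonian vector field of $h$. Up to Section~\ref{sec:global} we consider only perturbations of the harmonic oscillator,
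$$
V=\tfrac12x^2+W(t,x),\qquad W\in E,
$$
where $E$ is the space of smooth functions on $\RR^2$ which vanish for $t\notin[0,T]$ and satisfy the estimates (\ref{classV}).

The substitution $x+ip=e^{-it}\zeta$ transforms (\ref{newton}) into
\beq
\label{zeta}
\dot\zeta=-ie^{it}\,W_x\big(t,\Re(e^{-it}\zeta)\big),
\eeq
a Hamiltonian system with Hamiltonian $W(t,\Re(e^{-it}\zeta))$. Let $\zeta_W(t,z)$ be the solution equal to $z$ for large negative $t$. We call $z$ the label of the trajectory, and write $x_W(t,z)$, $p_W(t,z)$ for its position and momentum. Let $\Psi_W(z)$ be the value of $\zeta_W(t,z)$ for large positive $t$; then $\Phi_V=e^{-iT}\Psi_W$. Variation of constants gives
\beq
\label{var}
\partial_\epsilon\big|_{\epsilon=0}\Psi_{W+\epsilon v}=D\Psi_W\,J\nabla(I_Wv),\qquad
(I_Wv)(z)=\int v(t,x_W(t,z))\,dt .
\eeq

Let $Z_W(t,x,p)$ be the label of the trajectory passing through $(x,p)$ at time $t$. Functions $f,g$ of the label define first integrals $F=f\circ Z_W$, $G=g\circ Z_W$, that is, solutions of $LF=LG=0$. If $f$ has compact support, then by conservation of area
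\beq
\label{dual}
\int (I_Wv)f\,dz=\iint v\,\rho_F\,dx\,dt,\qquad \rho_F(t,x)=\int F(t,x,p)\,dp .
\eeq

Finally, we recall the generating function of Poincar\'e. Let $\Psi$ be area-preserving, $|D\Psi-1|\le1/2$. Then $m=(\id+\Psi)/2$ is a diffeomorphism of the plane. For $Y=(\Psi-\id)\circ m^{-1}$ we have $m^{-1}=\id-Y/2$ and $\Psi\circ m^{-1}=\id+Y/2$. These two maps have the same Jacobian, which means that $\mathop{\mathrm{div}}Y=0$. Hence $Y=J\nabla S$, where $S$ is unique up to a constant, and
\beq
\label{gen}
\Psi\circ\big(\id-\tfrac12J\nabla S\big)=\id+\tfrac12J\nabla S .
\eeq
Conversely, every $S$ with $|D^2S|\le1/4$ generates such a map $\Psi$ by (\ref{gen}). If $S$ depends on a parameter $\epsilon$, differentiation of (\ref{gen}) gives $\partial_\epsilon\Psi=Dm\,J\,(\nabla\partial_\epsilon S)\circ m$. Since $D\Psi\,J\,D\Psi^{T}=J$, we have $Dm\,J=D\Psi\,J\,Dm^{T}$, and we obtain the Hamilton--Jacobi equation
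\beq
\label{HJ}
\partial_\epsilon\Psi=D\Psi\,J\nabla\big((\partial_\epsilon S)\circ m\big).
\eeq
Comparing (\ref{var}) and (\ref{HJ}), we see that the linearization of our problem is the equation
\beq
\label{lin}
I_Wv=h
\eeq
for a function $v(t,x)$.

\section{Reduction to a nonlocal elliptic equation}
\label{sec:red}

Let $g\in C_c^\infty(\RR^2)$. The Cauchy integral
$$
\mathcal C(t,x,\lambda)=\frac1\pi\int\frac{G(t,x,p)}{\lambda-p}\,dp
$$
is holomorphic for $\Im\lambda>0$. Writing $\lambda=p+(\lambda-p)$, integrating by parts and using $LG=0$, we find
$$
\big(\partial_t+\lambda\partial_x-V_x\partial_\lambda\big)\mathcal C=\frac1\pi\,\partial_x\rho_G .
$$
The source does not depend on $\lambda$. The boundary value of $\mathcal C$ is $HG-iG$, where $H$ is the Hilbert transform in $p$. Together with the derivatives of $LG=0$, this gives
\beq
\label{comm}
L(HG)=\frac1\pi\,\partial_x\rho_G,\qquad LG_p=-G_x,\qquad LG_x=V_{xx}G_p .
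\eeq
Since $\partial_pH$ has the symbol $|\xi|$,
$$
\mathcal E(t,x):=-\int (HG)\,G_p\,dp=\frac1{2\pi}\iint\frac{(G(t,x,p)-G(t,x,p'))^2}{(p-p')^2}\,dp\,dp' .
$$
The flow preserves area and $G$ has compact support in $(x,p)$. Therefore (\ref{comm}) and $\int G_p\,dp=0$ imply
\begin{align*}
\frac{d}{dt}\int\mathcal E\,dx&=\iint (HG)\,G_x\,dx\,dp,\\
\frac{d^2}{dt^2}\int\mathcal E\,dx&=\frac1\pi\int(\partial_x\rho_G)^2dx-\int V_{xx}\,\mathcal E\,dx .
\end{align*}
Multiplying by a function $\chi\in C_c^\infty(0,T)$ and integrating, we get
\beq
\label{virial}
\iint\chi\,(\partial_x\rho_G)^2dx\,dt=\pi\iint\mu\,\mathcal E\,dx\,dt,\qquad \mu=\ddot\chi+\chi\,(1+W_{xx}).
\eeq

The right-hand side is an integral over $(t,x,p,p')$, that is, over pairs of trajectories which cross at $(t,x)$. Let us use their labels $z,z'$ as variables. By conservation of area,
$$
dt\,dx\,dp\,dp'=\delta\big(x_W(t,z)-x_W(t,z')\big)\,dt\,dz\,dz' .
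$$
For $z\ne z'$ the zeros $t_j$ of $x_W(t,z)-x_W(t,z')$ are simple, because the derivative $p-p'$ cannot vanish at a zero. We integrate in $t$ first and polarize. Therefore we proved

\begin{lemma}
\label{lem:id}
For all $f,g\in C_c^\infty(\RR^2)$,
\beq
\label{Q}
\iint\chi\,\partial_x\rho_G\,\partial_x\rho_F\,dx\,dt=Q_W(g,f),
\eeq
where
$$
Q_W(g,f)=\frac12\iint\kappa_W(z,z')\,\frac{(g(z)-g(z'))(f(z)-f(z'))}{|z-z'|^3}\,dz\,dz',
$$
\beq
\label{kappa}
\kappa_W(z,z')=\sum_j\mu\big(t_j,x_W(t_j,z)\big)\,\frac{|z-z'|^3}{|p_W(t_j,z)-p_W(t_j,z')|^3}.
\eeq
\end{lemma}

Whenever $\chi$ appears below, we assume that $T>\pi$ and that $\chi\in C_c^\infty(0,T)$ is a fixed function such that
\beq
\label{chi}
\sum_{j\in\mathbb Z}\chi(t+j\pi)\equiv1 .
\eeq
If $W=0$, the $t_j$ are spaced by $\pi$ and the fractions in (\ref{kappa}) are equal to $1$. Hence $\kappa_0\equiv1$.

By (\ref{dual}) and (\ref{Q}), the substitution $v=-\chi\,\partial_x^2\rho_G$ reduces (\ref{lin}) to
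\beq
\label{weak}
Q_W(g,f)=\int hf\,dz\quad\mbox{for all } f .
\eeq
For $W=0$ this is the equation $2\pi(-\Delta)^{1/2}g=h$.

\section{Outline of the construction}

The proof consists of the following steps.
\begin{enumerate}
\item A trajectory of amplitude $|z|$ spends a time of order $1/|z|$ in the region where the force $W_x$ is appreciable. We deduce that the generating function of $\Psi_W$ decays like $|z|^{-\nu}$, and that its nonlinear part decays like $|z|^{-2}$. Estimates of derivatives at infinity follow from the covariance of the problem under similarities of the plane.
\item For small $W$ we show that $\kappa_W$ is close to $1$ and depends smoothly on these similarities.
\item We solve (\ref{weak}) by the Lax--Milgram lemma for $h=O(|z|^{-2})$. For $W=0$ we also solve (\ref{lin}) for $h=O(|z|^{-\nu})$, by the Radon inversion formula.
\item The second of these solutions is a first approximation for the nonlinear problem. The first is used in a Newton iteration with smoothing. This realizes all maps close to the identity.
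\item We factor an arbitrary element of $\cG$ into a linear map and maps close to the identity. A change of time and scale compresses the resulting process into the interval $[0,T]$.
\end{enumerate}

\section{Notation and conventions on estimates}
\label{sec:not}

For functions $f(z)$ and $w(t,x)$ we use the norms
\begin{align*}
|f|_{\gamma,s}&=\max_{|\alpha|\le s}\,\sup\,\jp{z}^{\gamma+|\alpha|}|\partial^\alpha f|,\\
\|w\|_{\gamma,s}&=\max_{j+k\le s}\,\sup\,\jp{x}^{\gamma+k}|\partial_t^j\partial_x^kw| .
\end{align*}
The space $\cS_\gamma$ consists of the functions with all norms $|f|_{\gamma,s}$ finite. We abbreviate $\|W\|_s=\|W\|_{\nu,s}$ and $|f|_s=|f|_{2,s}$. The subspace of $E$ formed by the functions vanishing for $t\notin\mathop{\mathrm{supp}}\chi$ is denoted by $E_\chi$.

Each estimate involves finitely many given functions from $E$ or $\cS_\gamma$. Let $N_s$ be $1$ plus the sum of their norms of order $s$. For a positive weight $\omega$ and a group of variables $y$, we write
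$$
u=O_y(\omega)
$$
if there is an integer $d$ such that $|\partial_y^\alpha u|\le C_\alpha N_{|\alpha|+d}\,\omega$ for all $\alpha$. The constants may depend on $\nu,T,\chi$ and on an upper bound for $N_d$, and they are uniform in all remaining variables. The important point is that $d$ does not depend on $\alpha$. These estimates are preserved by products, compositions, differential equations and implicit functions (Lemma~\ref{lem:rules} of the Appendix). We call $W$ \emph{small} if $\|W\|_d\le\delta$. The integer $d\ge2$ will be increased, and the constant $\delta\le1$ decreased, finitely many times.

Let $\sigma=(a,\theta,b)$ range over the ball $|\sigma|\le1$ in $\RR\times\RR\times\CC$. It acts on labels by a similarity, and on the extended phase space by a symmetry of the harmonic oscillator:
$$
\sigma z=e^{a+i\theta}z+b,\qquad
\sigma(t,x+ip)=\big(t+\theta,\ e^a(x+ip)+be^{-i(t+\theta)}\big).
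$$
The second action projects to the variables $(t,x)$. We put $W^\sigma=e^{-2a}\,W\circ\sigma$. Substitution into (\ref{zeta}) shows that
\beq
\label{cov}
\zeta_W(t+\theta,\sigma z)=\sigma\,\zeta_{W^\sigma}(t,z).
\eeq
Hence $\Psi_W\circ\sigma=\sigma\circ\Psi_{W^\sigma}$, and the same relation holds for $Z_W$ and for $m_W=(\id+\Psi_W)/2$. The function $W^\sigma$ vanishes for $t\notin[-1,T+1]$, and
\beq
\label{Wsigma}
\partial_x^kW^\sigma=O_{t,x,\sigma}(\jp{x}^{-\nu-k})\quad\mbox{for each fixed } k .
\eeq

The generators of the action on labels are $\partial_x$, $\partial_p$, $x\partial_x+p\partial_p$ and $x\partial_p-p\partial_x$. Over $\cS_0$ they span the same module as $\jp{z}\partial_x$, $\jp{z}\partial_p$. The generators on the $(t,x)$ plane are $\partial_t$, $x\partial_x$, $\cos t\,\partial_x$ and $\sin t\,\partial_x$. Consequently we have the equivalences of norms
\beq
\label{equiv}
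\begin{aligned}
|f|_{\gamma,s}&\asymp\max_{|\alpha|\le s}\sup\,\jp{z}^\gamma\big|\partial_\sigma^\alpha(f\circ\sigma)\big|_{\sigma=0},\\
\|w\|_{\gamma,s}&\asymp\max_{|\alpha|\le s}\sup\,\jp{x}^\gamma\big|\partial_\sigma^\alpha(w\circ\sigma)\big|_{\sigma=0}.
\end{aligned}
\eeq

\section{Some estimates on the trajectories and their crossings}
\label{sec:est}

The zeros of the cosine are simple. Hence, if $x(t)-\Re(e^{-it}z)$ is bounded, then
\beq
\label{time}
\int_{-1}^{T+1}\jp{x(t)}^{-\nu}dt\le C\jp{z}^{-\nu},\qquad
\int_{-1}^{T+1}\jp{x(t)}^{-1-\nu}dt\le C\jp{z}^{-1}.
\eeq

\begin{lemma}
\label{lem:flow}
Let $W,u\in E$, $|\epsilon|\le1$, and let $\zeta^\sigma(t,z)$ be the solution of (\ref{zeta}) for the potential $(W+\epsilon u)^\sigma$. Then
\beq
\label{flow}
\zeta^\sigma(t,z)-z=O_{z,\sigma,\epsilon}(\jp{z}^{-1}),
\eeq
and the same holds for the inverse of the map $z\mapsto\zeta^\sigma(t,z)$. If $u=0$ and $\|W\|_2\le1$, then
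\beq
\label{flowsmall}
|\zeta^\sigma-z|+|D_z\zeta^\sigma-1|\le C\|W\|_2\,\jp{z}^{-1}.
\eeq
\end{lemma}

Indeed, by (\ref{Wsigma}) the right-hand side of (\ref{zeta}) is $O_{\zeta,\sigma,\epsilon}(1)$. Therefore $\zeta^\sigma-z=O_{z,\sigma,\epsilon}(1)$. Substituting this back, we see that the right-hand side, evaluated on the trajectory $x(t)$, is $O_{z,\sigma,\epsilon}(\jp{x(t)}^{-1-\nu})$. Integration and (\ref{time}) give (\ref{flow}). The right-hand side and its first $z$-derivatives are bounded by $C\|W\|_2\jp{x(t)}^{-1-\nu}$ when $u=0$, and this gives (\ref{flowsmall}). For the inverse map we solve (\ref{zeta}) backwards. \qed

By (\ref{cov}),
$$
(I_Wv)(\sigma z)=e^{2a}\int v^\sigma(t,x_{W^\sigma}(t,z))\,dt=O_\sigma(\jp{z}^{-\nu}),
$$
where we used (\ref{Wsigma}), (\ref{flow}) and (\ref{time}). Thus $I_Wv\in\cS_\nu$ by (\ref{equiv}). Similarly, (\ref{cov}) and (\ref{flow}) give $\Psi_W-\id\in\cS_1$, so that $D\Psi_W\in\cS_0$. No smallness has been used. Integrating (\ref{var}) along the segment from $0$ to $W$, we obtain
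\beq
\label{nec}
\Psi_W-\id\in\cS_{1+\nu}\qquad\mbox{for all } W\in E \mbox{ and all } T>0 .
\eeq

Now let $W$ be small. By (\ref{flowsmall}), $\Psi_W$ has a generating function. Put
$$
P'(W)v=(I_Wv)\circ m_W^{-1},\qquad P(W)=\int_0^1P'(\epsilon W)W\,d\epsilon .
$$

\begin{prop}
\label{prop:P}
Let $W$ and $W+u$ be small, and let $v\in E$. Then $P(W)$ belongs to $\cS_\nu$ and generates $\Psi_W$. Moreover,
\beq
\label{Pdiff}
P(W+u)-P(W)=\int_0^1P'(W+\epsilon u)u\,d\epsilon,
\eeq
and for all $s\ge0$
\beq
\label{quad}
\begin{aligned}
\big|(P'(W+u)-P'(W))v\big|_s\le C_s\big(&\|u\|_{s+d}\|v\|_d+\|u\|_d\|v\|_{s+d}\\
&+\|W\|_{s+d}\|u\|_d\|v\|_d\big).
\end{aligned}
\eeq
\end{prop}

Note that the norm on the left is that of $\cS_2$. For the proof, consider the potential $U=W+\epsilon u$. We have $m_{U^\sigma}-\id=O_{z,\sigma,\epsilon}(\jp{z}^{-1})$. The same is true of the inverse map, since $m^{-1}-\id=-(m-\id)\circ m^{-1}$. By covariance,
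$$
(P'(U)v)(\sigma z)=e^{2a}\int v^\sigma(t,\xi)\,dt,\qquad \xi=x_{U^\sigma}\big(t,m_{U^\sigma}^{-1}(z)\big),
$$
and Lemma~\ref{lem:flow} gives $\xi-\Re(e^{-it}z)=O_{\sigma,\epsilon}(\jp{z}^{-1})$. The first inequality in (\ref{time}) shows that $P'(U)v\in\cS_\nu$. By (\ref{var}) and (\ref{HJ}), $P(W)$ generates $\Psi_W$, and the two sides of (\ref{Pdiff}) have the same gradient. Both tend to zero at infinity, so they are equal.

Next, the second inequality in (\ref{time}) gives
$$
\partial_\epsilon(P'(U)v)(\sigma z)=e^{2a}\int v^\sigma_x(t,\xi)\,\partial_\epsilon\xi\,dt=O_\sigma(\jp{z}^{-2}).
$$
At $\epsilon=0$ this expression is bilinear in $u,v$. We apply the estimate to $u/\|u\|_d$ and $v/\|v\|_d$, and use (\ref{equiv}). This bounds $|\partial_\epsilon(P'(U)v)|_s$ at $\epsilon=0$ by the right-hand side of (\ref{quad}). Integration along the segment from $W$ to $W+u$ completes the proof. \qed

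Let us turn to the kernel (\ref{kappa}).

\begin{prop}
\label{prop:kappa}
If $W$ is small, then $|\kappa_W-1|\le1/2$ and $\kappa_W(\sigma z,\sigma z')=O_\sigma(1)$, uniformly in $z\ne z'$.
\end{prop}

By (\ref{cov}), $\kappa_W(\sigma z,\sigma z')$ is the kernel at $(z,z')$ built from $W^\sigma$ and $\chi(t+\theta)$. Fix $z\ne z'$ and put $M=\max(\jp{z},\jp{z'})$. Let $x,p$ and $x',p'$ be the two trajectories for $W^\sigma$. The proof has three steps.

\begin{enumerate}
\item Put
$$
\eta(t,\sigma)=\frac{\zeta^\sigma(t,z)-\zeta^\sigma(t,z')}{|z-z'|},\qquad \eta_0=\frac{z-z'}{|z-z'|}.
$$
We claim that
\beq
\label{eta}
\eta-\eta_0=O_\sigma(1/M),\qquad |\eta-\eta_0|\le C\delta/M .
\eeq
If $|z-z'|\le M/2$, then $\jp{\cdot}\ge M/2$ on the segment from $z$ to $z'$, and we apply Lemma~\ref{lem:flow} to the $z$-derivative of $\zeta^\sigma-z$ on this segment. If $|z-z'|>M/2$, we apply it to $\zeta^\sigma-z$ at the two endpoints.

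\item The function $\varphi=(x-x')/|z-z'|$ satisfies $\varphi+i\dot\varphi=e^{-it}\eta$. Let $t_j^0$ be the zeros of $\Re(e^{-it}\eta_0)$; they are spaced by $\pi$. By (\ref{eta}), $\varphi$ has exactly one zero $t_j$ near each $t_j^0$ and no others, and
$$
|t_j-t_j^0|\le C\delta/M,\qquad \big||\dot\varphi(t_j)|-1\big|\le C\delta .
$$
The $j$-th term of (\ref{kappa}) is $\mu\,|\dot\varphi|^{-3}$, evaluated at the crossing. The number of nonzero terms is bounded. Comparing with $W=0$ and using (\ref{chi}), we get $|\kappa_W-1|\le C\delta\le1/2$.

\item It remains to differentiate in $\sigma$. Here the momenta may be as large as $M$, so we rescale time: $t=t_j^0+\tau/M$, $|\tau|\le1$. Then
\begin{align*}
\frac{dx}{d\tau}&=\frac pM,&\frac{d}{d\tau}\frac pM&=-\frac{x+W^\sigma_x(t,x)}{M^2},\\
\frac{d(M\varphi)}{d\tau}&=\dot\varphi,&\frac{d\dot\varphi}{d\tau}&=-\frac{1+c}{M^2}\,M\varphi,
\end{align*}
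where $c=\int_0^1W^\sigma_{xx}(t,\ell x+(1-\ell)x')\,d\ell$. The first two equations hold also for $x',p'$. As unknowns we take
$$
x-\Re(e^{-it_j^0}z),\quad x'-\Re(e^{-it_j^0}z'),\quad \frac pM,\quad\frac{p'}M,\quad M\varphi,\quad\dot\varphi .
$$
They are bounded for $|\tau|\le1$. At $\tau=0$ they are $O_\sigma(1)$, by (\ref{flow}) and (\ref{eta}). On bounded sets, the right-hand sides are $O(1)$ as functions of $\tau$, $\sigma$ and the unknowns, uniformly in $z,z'$. Hence all the unknowns are $O_{\tau,\sigma}(1)$. Also $|d(M\varphi)/d\tau|\ge\cos1-C\delta\ge1/2$. Therefore the zero $\tau_j=M(t_j-t_j^0)$ of $M\varphi$ is $O_\sigma(1)$. By composition, $\mu\,|\dot\varphi|^{-3}$ at the crossing is $O_\sigma(1)$ as well. \qed
\end{enumerate}

\section{Solution of the linearized problem}
\label{sec:lin}

For slowly decaying $g$ the integral $\rho_G$ may diverge, but its $x$-derivative makes sense. For $g\in\cS_\gamma$, $\gamma>0$, we put
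$$
w_g(t,x)=\int G_x(t,x,p)\,dp .
$$
By covariance,
$$
w_g\circ\sigma=\int\partial_x\big[(g\circ\sigma)\circ Z_{W^\sigma}\big]\,dp .
$$
By Lemma~\ref{lem:flow}, the integrand is $O_\sigma(\jp{x+ip}^{-1-\gamma})$. Hence $w_g\circ\sigma=O_\sigma(\jp{x}^{-\gamma})$, that is,
\beq
\label{w}
\|w_g\|_{\gamma,s}\le C_sN_{s+d},
\eeq
where $N_s$ is formed from $W$ and $g$.

\begin{prop}
\label{prop:R}
For small $W$ there is a linear operator $R(W):\cS_2\to E_\chi$ such that $P'(W)R(W)f=f$ and
\beq
\label{R}
\|R(W)f\|_s\le C_s\big(|f|_{s+d}+\|W\|_{s+d}\,|f|_d\big),\qquad s\ge0 .
\eeq
\end{prop}

The construction is linear in $f$, so we may assume that $|f|_d=1$. Let $N_s$ be formed from $W$ and $f$. We have to solve (\ref{lin}) with $h=f\circ m_W$. Note that $h\circ\sigma=(f\circ\sigma)\circ m_{W^\sigma}=O_\sigma(\jp{z}^{-2})$.

\begin{enumerate}
\item Let $\dot H$ be the completion of $C_c^\infty(\RR^2)$ in the norm $Q_0(g,g)^{1/2}$. It is embedded in $L^4$ (Lemma~\ref{lem:facts}), while $h\in L^{4/3}$. By Proposition~\ref{prop:kappa}, the form $Q_W$ is bounded and coercive on $\dot H$. The Lax--Milgram lemma gives a unique solution $g\in\dot H$ of (\ref{weak}).

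\item Let $Q^\sigma$ be the form with the kernel $\kappa_W(\sigma z,\sigma z')$. A change of variables shows that
$$
Q^\sigma(g\circ\sigma,k)=e^a\int(h\circ\sigma)\,k\,dz\quad\mbox{for all } k\in\dot H .
$$
By Proposition~\ref{prop:kappa}, $Q^\sigma$ is a smooth family of uniformly coercive forms, and its derivatives of order $s$ have norm at most $C_sN_{s+d}$. The same bound holds for the derivatives of $h\circ\sigma$ in $L^{4/3}$. Therefore $\sigma\mapsto g\circ\sigma$ is a smooth map into $\dot H$. The Leibniz rule, induction and (\ref{NN}) give
$$
\|\partial_\sigma^\alpha(g\circ\sigma)\|_{L^4}\le C\|\partial_\sigma^\alpha(g\circ\sigma)\|_{\dot H}\le C_\alpha N_{|\alpha|+d}.
$$
As in (\ref{equiv}), it follows that $\|\jp{z}^{|\alpha|}\partial^\alpha g\|_{L^4}\le C_\alpha N_{|\alpha|+d}$. We apply the embedding $W^{1,4}\subset C^0$ on the disc of radius $\jp{z}/2$ centred at $z$, rescaled to unit size. After increasing $d$, we get
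$$
|g|_{1/2,s}\le C_sN_{s+d}.
$$

\item Put $R(W)f=v=-\chi\,\partial_xw_g$. By (\ref{w}), $\|v\|_{3/2,s}\le C_sN_{s+d}$ with a larger $d$. This implies $v\in E_\chi$ and (\ref{R}).

\item Let $k\in C_c^\infty(\RR^2)$ and $\rho=\int k\circ Z_W\,dp$. We claim that
$$
\iint\chi\,w_g\,\partial_x\rho\,dx\,dt=Q_W(g,k).
$$
By Lemma~\ref{lem:id} this holds for $g_n(z)=\psi(z/n)g(z)$, where $\psi\in C_c^\infty$ equals $1$ near the origin. The $g_n$ are bounded in $\cS_{1/2}$, so $w_{g_n}\to w_g$ boundedly. The integrand of $Q_W(g_n,k)$ is at most $C\min(1,|z-z'|^2)\,|z-z'|^{-3}$, and it vanishes unless $z$ or $z'$ lies in the support of $k$. The claim follows by dominated convergence. Now (\ref{dual}) and (\ref{weak}) give
$$
\int(I_Wv)\,k\,dz=\iint\chi\,w_g\,\partial_x\rho\,dx\,dt=\int hk\,dz .
$$
Hence $I_Wv=h$, that is, $P'(W)v=f$. \qed
\end{enumerate}

At $W=0$ we can allow slower decay.

\begin{lemma}
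\label{lem:radon}
For every $S\in\cS_\nu$ there is $W_0\in E_\chi$ such that $P'(0)W_0=S$ and $\|W_0\|_s\le C_s|S|_{\nu,s+d}$ for all $s$.
\end{lemma}

We take $W_0=\frac1{2\pi}\chi\,H_xw_S$, where $w_S$ is computed for the zero perturbation and $H_x$ is the Hilbert transform in $x$. The estimate follows from (\ref{w}), linearity and Lemma~\ref{lem:facts}. If $S\in C_c^\infty$, then $w_S$ is the $x$-derivative of the Radon transform of $S$. The function $(H_xw_S)(t,\Re(e^{-it}z))$ is $\pi$-periodic in $t$, and by the Radon inversion formula its integral over a period is $2\pi S(z)$. By (\ref{chi}), $P'(0)W_0=I_0W_0=S$. A general $S$ is the limit of $\psi(z/n)S$ in $\cS_{\nu/2}$. The same estimate, with $\nu/2$ in place of $\nu$, allows us to pass to the limit. \qed

\section{Solving the nonlinear problem near the identity}
\label{sec:newton}

From now on $d$ and $\delta$ are fixed. Given a small $S\in\cS_\nu$, we solve the equation $P(W)=S$. We start from the potential $W_0$ of Lemma~\ref{lem:radon}. The initial error is
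$$
f_0=S-P(W_0)=-\int_0^1\big(P'(\epsilon W_0)-P'(0)\big)W_0\,d\epsilon .
$$
By (\ref{quad}), it belongs to $\cS_2$, and $|f_0|_s\le C_s\|W_0\|_{s+d}\|W_0\|_d$.

Let $K_0\ge2$ be large, $K_{n+1}=K_n^{3/2}$, and let $\Pi_n=\Pi_{K_n}$ be the smoothing operators of Lemma~\ref{lem:smooth}. We define
$$
v_n=R(\Pi_nW_n)\,\Pi_nf_n,\qquad W_{n+1}=W_n+v_n,\qquad f_{n+1}=S-P(W_{n+1}).
$$
All $W_n$ belong to $E_\chi$. By (\ref{Pdiff}) and Proposition~\ref{prop:R},
\beq
\label{err}
f_{n+1}=(f_n-\Pi_nf_n)-\int_0^1\big(P'(W_n+\epsilon v_n)-P'(\Pi_nW_n)\big)v_n\,d\epsilon .
\eeq
In particular, the errors remain in $\cS_2$, where $R$ is defined.

Choose $\delta_1$ so that $W$ and all $\Pi_KW$ are small whenever $W\in E_\chi$ and $\|W\|_d\le2\delta_1$. Put
$$
e_n=|f_n|_0,\qquad B_n(s)=1+\|W_n\|_{s+d}+|f_n|_s .
$$
Let us prove by induction that
\beq
\label{ind}
\|W_n\|_d\le\delta_1,\qquad e_n\le K_n^{-10d}.
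\eeq
Assume (\ref{ind}) up to the index $n$. Then $|\Pi_nf_n|_d\le C$, and (\ref{R}) gives
\beq
\label{vn}
\|v_n\|_d\le CK_n^{2d}e_n,\qquad \|v_n\|_{s+d}\le C_sK_n^{2d}B_n(s).
\eeq
We take $K_0$ so large that $\sum_nCK_n^{-8d}\le\delta_1/2$, and assume that $\|W_0\|_d\le\delta_1/2$. Then $\|W_{n+1}\|_d\le\delta_1$. We apply (\ref{quad}) to (\ref{err}), with $u=W_n-\Pi_nW_n+\epsilon v_n$. Since $\|u\|_d\le C_sK_n^{-s}B_n(s)+\|v_n\|_d$, we obtain for every $s$
\begin{align}
\label{high}
B_{n+1}(s)&\le C_sK_n^{2d}B_n(s),\\
\label{low}
e_{n+1}&\le C_sK_n^{-s}B_n(s)+CK_n^{4d}e_n^2 .
\end{align}
As $K_0\cdots K_{n-1}\le K_n^2$, (\ref{high}) implies
\beq
\label{high2}
B_n(s)\le C_s^{\,n}K_n^{4d}B_0(s).
\eeq
Take $s=21d$ and assume that $B_0(21d)\le2$. Then
$$
e_{n+1}\le 2C_{21d}^{\,n+1}K_n^{-17d}+CK_n^{-16d}\le K_n^{-15d}=K_{n+1}^{-10d}
$$
for all $n$, provided $K_0$ is large enough. We fix such a $K_0$. The three conditions on the initial step, $\|W_0\|_d\le\delta_1/2$, $B_0(21d)\le2$ and $e_0\le K_0^{-10d}$, hold if one norm $|S|_{\nu,s_0}$ is sufficiently small. This proves (\ref{ind}).

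Let us check convergence in all norms. By (\ref{high2}), $B_n(s)=O(K_n^{5d})$ for each $s$. Suppose that $e_n=O(K_n^{-\ell})$ with $\ell\ge10d$. Then (\ref{low}), with $s$ large, gives
$$
e_{n+1}=O(K_n^{4d-2\ell})=O(K_{n+1}^{-\ell-2d/3}).
$$
Hence $e_n$ and $\|v_n\|_d$ are $O(K_n^{-\ell})$ for every $\ell$. On the other hand, $\|v_n\|_{s+d}=O(K_n^{7d})$ for every $s$, by (\ref{vn}). By interpolation, $\sum v_n$ converges in all norms. The limit $W$ of $W_n$ belongs to $E_\chi$, and $P(W)=\lim P(W_n)=S$ by (\ref{Pdiff}).

The convergence is uniform for $S$ in bounded subsets of $\cS_\nu$. Moreover, by (\ref{R}), (\ref{quad}) and induction, $W_0$ and each $v_n$ tend to zero as $S\to0$. Combining these facts we obtain

\begin{theorem}
\label{th:local}
Let $T>\pi$. There are $s_0$ and $\delta_0>0$ with the following property. If $S\in\cS_\nu$ and $|S|_{\nu,s_0}\le\delta_0$, then the map generated by $S$ is equal to $\Psi_W$ for some $W\in E$ vanishing for $t$ near $0$ and $T$. If $S\to0$ in all norms of $\cS_\nu$, then $W\to0$ in all norms of $E$.
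\end{theorem}

\section{From maps close to the identity to arbitrary maps}
\label{sec:global}

We first factor the target.

\begin{lemma}
\label{lem:frag}
Let $\Psi$ be an area-preserving diffeomorphism with $\Psi-\id\in\cS_{1+\nu}$. Then $\Psi$ is a finite composition of maps generated by functions $S\in\cS_\nu$ with $|S|_{\nu,s_0}\le\delta_0$.
\end{lemma}

Let $u$ be $\Psi-\id$ multiplied by $1-\psi(z/n)$, where $n$ is so large that $|Du|\le1/2$. The field $Y=u\circ(\id+u/2)^{-1}$ belongs to $\cS_{1+\nu}$. As in Section~\ref{sec:mech}, it is divergence-free outside a disc. Its flux through large circles is constant and tends to zero, so it vanishes. Hence $Y=J\nabla S$ outside a disc, where $S$ satisfies the estimates of $\cS_\nu$. Cutting $S$ off sufficiently far out, we get $S_1\in\cS_\nu$ with $|D^2S_1|\le1/4$. The map $\Psi_1$ generated by $S_1$ agrees with $\Psi$ near infinity. Thus $\Psi=\Psi_1\circ\Psi_2$, where $\Psi_2$ has compact support.

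Each of the two factors is the time-one map of a Hamiltonian $h_\epsilon$, $0\le\epsilon\le1$, which is bounded in $\cS_\nu$. For $\Psi_2$ this is part 3 of Lemma~\ref{lem:facts}. For $\Psi_1$ we use the maps generated by $\epsilon S_1$; by (\ref{HJ}) their Hamiltonian is $S_1\circ(\id+\frac\epsilon2J\nabla S_1)^{-1}$.

Now divide $[0,1]$ into intervals of length $1/N$. Let $\Psi^\epsilon$ be the flow started at the beginning of one of them, and $m^\epsilon=(\id+\Psi^\epsilon)/2$. For large $N$, (\ref{HJ}) shows that the flow map over this interval is generated by
$$
\int h_\epsilon\circ\Psi^\epsilon\circ(m^\epsilon)^{-1}\,d\epsilon .
$$
By part 4 of Lemma~\ref{lem:facts} the integrand is bounded in $\cS_\nu$. So each norm of the integral is $O(1/N)$. \qed

Apply Theorem~\ref{th:local} with $T=2\pi$ to each factor, and let the resulting perturbations act during consecutive periods of the oscillator. Their time supports are disjoint, so their sum $U$ is smooth. We obtain
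\beq
\label{U}
\Psi=\Psi_U,\qquad U \mbox{ supported in } (0,2\pi N)\times\RR,
\eeq
where $N$ is now the number of factors.

To shorten the time we use the classical Ermakov--Lewis transformation \cite{Le}. Let $r(t)>0$ be smooth on $[0,T]$, with $r(0)=1$, $\dot r(0)=0$, and let $\vartheta(t)=\int_0^tr^{-2}$. If $y(\vartheta)$ solves $y''+y+U_y(\vartheta,y)=0$, a direct computation shows that $x(t)=r(t)\,y(\vartheta(t))$ solves (\ref{newton}) with
\beq
\label{lens}
V=\tfrac12q(t)x^2+r^{-2}U(\vartheta(t),x/r),\qquad q=r^{-4}-\ddot r/r .
\eeq
Here $p=\dot ry+y'/r$. Therefore, if $U$ vanishes for $\vartheta\notin(0,\vartheta(T))$,
\beq
\label{lensmap}
\Phi_V=\Gamma\,e^{-i\vartheta(T)}\,\Psi_U,\qquad
\Gamma=\begin{pmatrix}r(T)&0\\ \dot r(T)&1/r(T)\end{pmatrix}.
\eeq
The transformation (\ref{lens}) preserves the estimates (\ref{classV}) in both directions.

Every $V\in\cV_T$ has the form (\ref{lens}). Indeed, one takes $r=|\xi|$, where $\ddot\xi+q\xi=0$, $\xi(0)=1$, $\dot\xi(0)=i$. By (\ref{lensmap}) and (\ref{nec}), $\Phi_V\in\cG$.

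Conversely, let $\phi\in\cG$. Then $\phi=A\Psi$ with $\Psi-\id\in\cS_{1+\nu}$, and we choose $U$ as in (\ref{U}). Write $A=\Gamma e^{-i\vartheta_0}$, where $\Gamma$ is lower triangular with positive diagonal. This prescribes $r(T)$ and $\dot r(T)$. Near $t=0$ and near $t=T$, let $r$ be the solution of $\ddot r=r^{-3}$ with the prescribed data, so that $q=0$ there. By decreasing $r$ continuously in the middle of the interval we can give $\vartheta(T)$ any sufficiently large value. We choose $\vartheta(T)\ge2\pi N$ congruent to $\vartheta_0$ modulo $2\pi$. Then $V\in\cV_T$ and $\Phi_V=\phi$. Therefore we proved

\begin{theorem}
\label{th:main}
Let $0<\nu<1$ and $T>0$. A map of the plane is the time-$T$ map of the Newton equation (\ref{newton}) with a potential $V\in\cV_T$ if and only if it belongs to $\cG$.
\end{theorem}

Let us note three consequences.

\begin{cor}
\label{cor:disc}
Let $\iota_0,\iota_1$ be smooth area-preserving embeddings of a closed round disc into the plane, and let $T>0$. There is $V\in C_c^\infty((0,T)\times\RR)$ such that $\Phi_V\circ\iota_0=\iota_1$.
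\end{cor}

Let the disc be centred at $0$. The embeddings $\epsilon^{-1}(\iota_k(\epsilon z)-\iota_k(0))+\epsilon\iota_k(0)$ join the linear map $D\iota_k(0)$ to $\iota_k$. They are generated by Hamiltonians defined on the moving discs. Extending these with compact support, we extend $\iota_k$ to an element $\phi_k$ of $\cG$. We apply Theorem~\ref{th:main} to $\phi_1\circ\phi_0^{-1}$, and cut the potential off outside the interval visited by the relevant trajectories. \qed

\begin{cor}
Let $T>0$ and $\phi\in\cG$. There is one potential $V\in\cV_T$ which steers every solution of the Liouville equation from $F(0)$ to $F(T)=F(0)\circ\phi^{-1}$. If $F(0)\in C_c^\infty(\RR^2)$, the densities reachable in time $T$ by smooth potentials with complete flow are exactly the images of $F(0)$ under compactly supported area-preserving diffeomorphisms.
\end{cor}

The first statement is Theorem~\ref{th:main}. For the second it remains to observe that cutting off the Hamiltonian outside a large disc does not change the evolution of $F(0)$. \qed

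The second statement holds also for the one-dimensional Vlasov--Poisson equation with an external potential as control: one subtracts from $V$ the self-consistent potential of the solution just constructed.

For the last consequence, let $V_0(x),V_1(x)\ge0$ be smooth potentials tending to infinity as $|x|\to\infty$, each having a single critical point, which is nondegenerate. Let $\Omega_k(z)$ be the area enclosed by the energy curve of $V_k$ through $z$.

\begin{cor}
For every $T>0$ and $\Omega_*>0$ there is a smooth potential $V$, equal to $V_0$ near $t=0$ and to $V_1$ near $t=T$, such that $\Omega_1(z(T))=\Omega_0(z(0))$ for all trajectories with $\Omega_0(z(0))\le\Omega_*$.
\end{cor}

Action-angle variables give area-preserving embeddings $j_k$ of the disc of area $\Omega_*$ with $\Omega_k(j_k(z))=\pi|z|^2$. They are smooth at the centre by the isochoric Morse lemma \cite{CV}. We switch $V_0$ off monotonically on $[0,T/3]$, and switch $V_1$ on monotonically on $[2T/3,T]$. The energy does not increase along the first flow, nor along the second one run backwards, so both are defined. Let $\iota_0$ be $j_0$ transported forward to $t=T/3$, and let $\iota_1$ be $j_1$ transported back to $t=2T/3$. Corollary~\ref{cor:disc} provides the potential on the middle third. \qed

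We finally indicate the limits of the method. If $T<\pi$, the Fourier transform of $I_0v$ vanishes on an open cone, so the linearization at $W=0$ is not onto. With $n\ge2$ degrees of freedom, the corresponding Fourier transform is supported on a one-parameter family of $n$-planes in $\RR^{2n}$, for every $T$. The proof of Theorem~\ref{th:local} does not extend to either case.

\section{Appendix. Standard facts used in the proofs}

\begin{lemma}
\label{lem:smooth}
The norms $|\cdot|_{\gamma,s}$ and $\|\cdot\|_s$ satisfy the interpolation inequality
$$
\|u\|_s\le C\,\|u\|_{s_1}^{\frac{s_2-s}{s_2-s_1}}\|u\|_{s_2}^{\frac{s-s_1}{s_2-s_1}},\qquad s_1<s<s_2 .
$$
For $K\ge1$ there are linear operators $\Pi_K:\cS_2\to\cS_2$ and $\Pi_K:E_\chi\to E$ such that, in the respective norms and for $s\le s'$,
$$
\|\Pi_Ku\|_{s'}\le CK^{s'-s}\|u\|_s,\qquad \|u-\Pi_Ku\|_s\le CK^{s-s'}\|u\|_{s'} .
$$
\end{lemma}

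For the $C^s$ norms of functions supported in a fixed compact set, these are the classical statements of \cite[Appendix A]{Ho}; there $\Pi_K$ is a convolution followed by a fixed cutoff. In our case we decompose $u$ by a dyadic partition of unity in $\jp{z}$ or $\jp{x}$, and rescale $z$ or $x$ in the $j$-th piece by $2^j$. Our norms are equivalent to the supremum over $j$ of the $C^s$ norms of the rescaled pieces, multiplied by $2^{j\gamma}$ (with $\gamma=\nu$ for potentials). We treat each piece separately and sum. \qed

In particular, if $N_d$ is bounded, then
\beq
\label{NN}
N_{d+j}N_{d+k}\le C_{jk}N_{d+j+k}.
\eeq

\begin{lemma}
\label{lem:rules}
The notation of Section~\ref{sec:not} obeys the following rules.
\begin{enumerate}
\item $O_y(\omega_1)\cdot O_y(\omega_2)=O_y(\omega_1\omega_2)$.
\item If $u=O_y(\omega)$, and $y(\lambda)$ has first derivatives $O_\lambda(1)$, then $u\circ y=O_\lambda(\omega\circ y)$.
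\item Let $y(t,\lambda)$ solve $\dot y=X(t,y,\lambda)$ on a bounded interval. If $X=O_{y,\lambda}(1)$ along the solution and the initial value has first derivatives $O_\lambda(1)$, then $y$ has first derivatives $O_\lambda(1)$. If also $X=O_{t,y,\lambda}(1)$, the same holds with respect to $(t,\lambda)$.
\item Let $y(\lambda)$ solve $X(y,\lambda)=0$. If the first derivatives of $X$ are $O_{y,\lambda}(1)$ and $(\partial_yX)^{-1}$ is bounded, then $y$ has first derivatives $O_\lambda(1)$.
\end{enumerate}
\end{lemma}

The first rule follows from (\ref{NN}). For the others we increase $d$ so that all first derivatives involved are bounded, and a derivative of order $k\ge1$ is at most $C_kN_{d+k-1}$. A derivative of order $s$ of a composition is a sum of products of one outer derivative of order $k$ and $k$ inner derivatives of orders $s_1+\dots+s_k=s$. By (\ref{NN}), each product is bounded by
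$$
CN_{d+k-1}\prod_iN_{d+s_i-1}\le CN_{d+s-1},
$$
times the weight. This proves rule 2. In rules 3 and 4, the derivative of order $s$ of $y$ solves a linear equation with coefficient $\partial_yX$, whose source consists of such products of lower derivatives. We conclude by induction, using Gronwall's inequality in rule 3. \qed

\begin{lemma}
\label{lem:facts}
\begin{enumerate}
\item For $g\in C_c^\infty(\RR^2)$ one has $\|g\|_{L^4}^2\le CQ_0(g,g)$.
\item If $0<\gamma<1$, then $\|H_xw\|_{\gamma,s}\le C_s\|w\|_{\gamma,s+1}$.
\item Every compactly supported area-preserving diffeomorphism of the plane is the time-one map of a smooth, compactly supported, time-dependent Hamiltonian.
\item Consider diffeomorphisms $\id+u$ with $u$ in a bounded subset of $\cS_{1+\nu}$ and with Jacobians bounded below. Their inverses and pairwise compositions satisfy conditions of the same kind, and composition with them is uniformly bounded on each $\cS_\gamma$. The flow maps, for times at most $1$, of vector fields bounded in $\cS_{1+\nu}$ form such a family.
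\end{enumerate}
\end{lemma}

Part 1 is the fractional Sobolev inequality \cite[Theorem 6.5]{DPV}. For part 2, we split the integral defining $H_xw$ at $|x-y|=\jp{x}/2$. The mean value theorem in the inner part, and $0<\gamma<1$ in the outer part, give the estimate for $s=0$. The general case follows because $H_x$ commutes with $\partial_t$, $\partial_x$ and $x\partial_x$. Part 3 is the well-known consequence of the theorems of Smale \cite{Sm} and Moser \cite{Mo1} that this group is connected. Part 4 follows from the chain rule and Gronwall's inequality, since these maps move points by a bounded distance. \qed

\end{document}
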